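\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,centering,total={6in,8.6in}]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\MCG}{MCG(\Sigma)}
\newcommand{\CC}{\mathcal C(\Sigma)}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\FF}{\mathbb F_2}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\interior}{int}

\begin{document}
\title{Generic convex-cocompact subgroups are separable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subgroup of the mapping class group of a closed surface is separable if it is generated by large powers of independent pseudo-Anosovs or, with high probability, by finitely many long random walks. Given a coboundedness constant, the same holds for all convex-cocompact subgroups of bounded rank with large enough translation lengths, and for all but finitely many conjugacy classes of torsion-free two-generator ones. In each case the corresponding surface-by-free group is virtually compact special. This answers a question of Reid for these subgroups, though not in general.
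\end{abstract}

\maketitle

\section{Introduction}

A subgroup of a group $G$ is \emph{separable} when it is an intersection of finite-index subgroups of $G$. In topology, this is the property that turns immersions into embeddings in finite covers \cite{Scott}. By work of Agol and Wise, it holds for all quasiconvex subgroups of cubulated hyperbolic groups \cite{Agol,Wise}.

In mapping class groups, the role of quasiconvex subgroups is played by the \emph{convex-cocompact} subgroups of Farb--Mosher \cite{FM}, and \cite[Question 3.5]{Reid} asks if these are always separable. The virtually cyclic ones are \cite{LM}. A positive answer would follow from residual finiteness of certain hyperbolic groups \cite{BHMS}, but a hyperbolic group that is not residually finite has recently been announced \cite{OpenAI}. Hagen and Sisto \cite{HS} found the first unconditional examples that are not virtually cyclic. They proved a criterion based on conjugacy separability, and applied it to free groups constructed by Mj in a paper with an appendix by Manning--Mj--Sageev \cite{Mj}. Fournier-Facio \cite{FF} then removed the auxiliary hypotheses from the criterion, so that it covers all of Mj's groups. Those groups are designed to preserve a tree of curves with large subsurface projections, and we know of no essentially different examples for closed surfaces. In particular, the question appears to have been open for the most familiar convex-cocompact subgroups, those generated by large powers of pseudo-Anosovs \cite{Mosher,FM} or by random elements \cite{TT}.

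Our aim is to prove that these subgroups, and many more, are separable; see Corollary~\ref{cor:examples}.

Throughout, $\Sigma$ is a closed connected orientable surface of genus at least $2$, $N=\pi_1\Sigma$, and $\alpha$ is a fixed vertex of the curve graph $\CC$. For $H\leq\MCG$, let $\Gamma_H$ be the preimage of $H$ in $\Aut(N)$, an extension of $H$ by $N$. If $H$ is convex-cocompact then $\Gamma_H$ is hyperbolic \cite{FM,Ham05}, and $\partial H$ embeds in $\partial\CC$. A subgroup of a finitely generated group has \emph{codimension one} if its coset graph has more than one end. We begin with a criterion.

\begin{thm}\label{thm:criterion}
Let $H\leq\MCG$ be free and convex-cocompact. Then $\Gamma_H$ is virtually compact special if and only if it has a quasiconvex subgroup of codimension one. In that case, every finitely generated subgroup of $H$ is separable in $\MCG$.
\end{thm}

The appendix of \cite{Mj} reaches virtual specialness from an \emph{embedded} quasiconvex track. Theorem~\ref{thm:criterion}, which rests on \cite{GM}, lets us use immersed ones. Our main theorem is proved by constructing them.

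Let $\mathcal G$ be a finite connected graph. Suppose that we are given a subgroup $H_v\leq\MCG$ for each vertex $v$, and an element $h_e\in\MCG$ for each oriented edge $e$, with $h_{\bar e}=h_e^{-1}$. Consider the products $g_0h_{e_1}g_1\cdots h_{e_r}g_r$, where $e_1\cdots e_r$ is a closed path at a base vertex and $g_i$ lies in the group of the vertex reached after $i$ steps. They form a subgroup $H$, which is a quotient of the free product of $\pi_1\mathcal G$ and the $H_v$. When $\mathcal G$ has one vertex, $H$ is just the group generated by $H_v$ and the $h_e$.

\begin{thm}\label{thm:combination}
For each vertex $v$, let $H_v$ be a free (possibly trivial) convex-cocompact subgroup with $\Gamma_{H_v}$ virtually compact special. To the oriented edges $e$ starting at $v$, assign points $\lambda_e\in\partial\CC-\partial H_v$ in distinct $H_v$--orbits. If $h_e\alpha$ is sufficiently close to $\lambda_e$ for every $e$, then $H$ is isomorphic to the above free product, $H$ is convex-cocompact, and $\Gamma_H$ is virtually compact special.
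\end{thm}

Say that $H\leq\MCG$ is \emph{$\kappa$--cobounded} if it preserves a non-empty subset $X$ of Teichm\"uller space such that all surfaces in $X$ have systole at least $1/\kappa$, and all Teichm\"uller segments with endpoints in $X$ stay within distance $\kappa$ of $X$. Every convex-cocompact subgroup is $\kappa$--cobounded for some $\kappa$, because its orbits are quasiconvex \cite{FM}.

\begin{cor}\label{cor:examples}
Let $n\geq1$ and $\kappa>0$. In each of the following cases, $H$ is free, convex-cocompact and separable in $\MCG$, and $\Gamma_H$ is virtually compact special.
\begin{enumerate}
\item\label{item:powers} $H=\langle\phi_1^{k_1},\dots,\phi_n^{k_n}\rangle$, where the $\phi_i$ are independent pseudo-Anosovs and all $k_i$ are sufficiently large. When $n=2$, one can also take $k_1=1$.
\item\label{item:random} $H$ is generated by the positions at time $k$ of $n$ independent random walks, driven by a measure whose support generates a non-elementary subgroup as a semigroup. Here the conclusion holds with probability tending to $1$ as $k\to\infty$.
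\item\label{item:systole} $H$ is $\kappa$--cobounded and generated by $n$ elements, and its non-trivial elements have Teichm\"uller translation length at least a constant $L(\Sigma,n,\kappa)$.
\item\label{item:two} $H$ is $\kappa$--cobounded, torsion-free and generated by two elements, and lies outside a finite set of conjugacy classes depending only on $\Sigma$ and $\kappa$.
\end{enumerate}
\end{cor}

For these groups, the corollary also answers \cite[Question 1.1]{Mj}, which asks whether hyperbolic surface-by-free groups are virtually special, and in particular linear.

We do not settle Reid's question in general, even for free groups: our construction needs the elements $h_e$ to be long. By Theorem~\ref{thm:criterion}, the free case would follow from a positive answer to the following question, also from \cite{Mj}.

\begin{question}
Does $\Gamma_H$ have a quasiconvex subgroup of codimension one for every free convex-cocompact $H$?
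\end{question}

\subsection*{Outline of proofs}
Theorem~\ref{thm:criterion} is proved in Section~\ref{sec:codim}. There we also show that $K\leq\Gamma_H$ virtually has codimension one once $K\cap N$ has infinite index in $N$, $K$ surjects onto $H$, and $K$ fixes a non-zero mod $2$ homology class of $K\cap N$.

To explain Theorem~\ref{thm:combination}, suppose that $H=\langle h_1,\dots,h_n\rangle$. For each $i$ we find a finite cover of $\Sigma$ in which $\alpha$ and $h_i\alpha$ have disjoint lifts, and we cut along these lifts. Gluing the resulting surfaces along two copies of $\alpha$ gives a $2$--complex, whose fundamental group $K$ maps to $\Gamma_H$ and fixes the class of the two curves. In rank one, this is modelled on the immersed surfaces of Cooper--Long--Reid \cite{CLR}, which Dufour used to cubulate fibred $3$--manifolds \cite{Dufour}. The complex is also an immersed relative of the stairstep tracks of \cite{Mj}.

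The difficulty is that many surfaces meet along $\alpha$, and their limit sets must be kept apart. The main new step, Proposition~\ref{prop:piece}, chooses the covers so that, seen from a lift of $\alpha$, each limit set lies close to the endpoints of the leaves of $\lambda_e$ that cross this lift. These sets of endpoints are disjoint for different $e$. In Section~\ref{sec:combination}, ping-pong on the circle and the Cannon--Thurston map then show that $K$ embeds quasiconvexly. For non-trivial vertex groups, $\alpha$ is replaced by subsurfaces found in Section~\ref{sec:lemmas}. Corollary~\ref{cor:examples} is deduced in Section~\ref{sec:examples}.

\section{Preliminaries}

\subsection{Curve graphs and long edges}
The graph $\CC$ is hyperbolic \cite{MM}, and a finitely generated subgroup is convex-cocompact exactly when its orbit maps to $\CC$ are quasi-isometric embeddings \cite{KL,Ham05}. The non-trivial elements of a free convex-cocompact group $H$ are pseudo-Anosov with both fixed points in $\partial H$, so $H$ acts freely on $\partial\CC-\partial H$. The first two conclusions of Theorem~\ref{thm:combination} follow from a standard argument.

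\begin{lem}\label{lem:long}
In Theorem~\ref{thm:combination}, if each $h_e\alpha$ is close enough to $\lambda_e$, then the free product embeds in $\MCG$ as a convex-cocompact subgroup.
\end{lem}

\begin{proof}
Let $e,e'$ start at $v$, and let $g\in H_v$. As $\lambda_e\notin\partial H_v$, the Gromov products $(h_e\alpha\mid g\alpha)_\alpha$ are uniformly bounded. So are the products $(h_e\alpha\mid gh_{e'}\alpha)_\alpha$ with $(g,e')\neq(1,e)$. Indeed, the first bound shows that $(g\alpha\mid gh_{e'}\alpha)_\alpha$ is large for all but finitely many $g$, and then hyperbolicity gives the second bound. For the remaining $g$ we use $\lambda_e\neq g\lambda_{e'}$.

Hence, in the broken geodesic defined by a reduced word $g_0h_{e_1}g_1\cdots h_{e_r}g_r$, each subpath corresponding to $h_{e_i}g_ih_{e_{i+1}}$ is a uniform quasigeodesic. When all distances $d(\alpha,h_e\alpha)$ are large, the local-to-global principle shows that the whole path is one.
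\end{proof}

\subsection{Laminations}
Fix a hyperbolic metric on $\Sigma$. The action of $N$ on $S^1=\partial\HH$ extends to $\Aut(N)$. A \emph{line} is a geodesic in $\HH$, identified with its pair of endpoints. It is \emph{simple} if it crosses none of its $N$--translates. Simplicity is a closed, $\Aut(N)$--invariant condition.

Points $\lambda\in\partial\CC$ are minimal filling geodesic laminations \cite{Klarreich,Ham06}. By a \emph{leaf} of $\lambda$ we mean a leaf of its preimage in $\HH$. The complementary regions of that preimage are ideal \emph{polygons}. Let $\lambda^*$ be the set of lines that cross no leaf. It consists of the leaves and the diagonals of the polygons, and all these lines are simple. We use the following standard facts; see \cite{Ham06} for the first and \cite{CB} for the second.

\begin{enumerate}[(L1)]
\item If curves $c_k$ converge to $\lambda$ in $\CC\cup\partial\CC$, then every leaf is a limit of lifts of the $c_k$. Hence every limit of such lifts lies in $\lambda^*$.
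\item No leaf is isolated, every half-leaf has dense image in $\lambda$, and a point of $S^1$ is an endpoint of at most two leaves. Distinct lines of $\lambda^*$ that cross or share an endpoint are sides or diagonals of one polygon.
\item A simple line that shares an endpoint with a leaf lies in $\lambda^*$, because its translates accumulate on every leaf. In particular, leaves of distinct points of $\partial\CC$ have no common endpoint.
\item If $N_0\leq N$ has infinite index, then no half-leaf projects into a compact subset of $\HH/N_0$.
\end{enumerate}

Recall Scott's theorem \cite{Scott}: if $G\leq N$ is finitely generated, every compact subset of $\HH/G$ embeds in an intermediate finite cover of $\Sigma$. It implies (L4), since the preimage of $\lambda$ in a finite cover is still minimal and filling, so none of its half-leaves lies in a proper essential subsurface.

\subsection{Extension groups}
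For convex-cocompact $H$, we use three results about $\Gamma_H$.
\begin{enumerate}[(E1)]
\item The inclusion $N\to\Gamma_H$ extends continuously to an equivariant surjection $\pi_H\colon S^1\to\partial\Gamma_H$, the Cannon--Thurston map. It identifies distinct points $p,q$ if and only if the line $pq$ lies in $\lambda^*$ for some $\lambda\in\partial H$ \cite{Mitra97,Mitra98,MR}.
\item Finitely generated infinite-index subgroups of $N$ are quasiconvex in $\Gamma_H$ \cite{DKL,MR}.
\item If $\Gamma_H$ is virtually compact special, then it is conjugacy separable \cite{MZ}, and this implies that $H$ is separable in $\MCG$ \cite[Theorem A]{FF}.
\end{enumerate}

We write $\Lambda K$ for the limit set of a subgroup $K$. Since $\Lambda N=\partial\Gamma_H$, a quasiconvex subgroup of infinite index in $\Gamma_H$ meets $N$ in a subgroup of infinite index in $N$. A subgroup $K$ of a hyperbolic group is quasiconvex if all its limit points are conical, or if the geodesics joining its limit points stay in a bounded neighbourhood of $K$ \cite{Swenson}.

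\section{Subgroups of codimension one}\label{sec:codim}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
If $\Gamma_H$ is virtually compact special, then a suitable hyperplane stabiliser is quasiconvex of codimension one.

Conversely, given such a subgroup, Sageev's construction \cite{Sag95,Sag97} yields a cocompact action of $\Gamma_H$ on a CAT(0) cube complex, with quasiconvex hyperplane stabilisers and no global fixed point. By \cite[Theorem A]{GM}, the cell stabilisers are then quasiconvex. By \cite[Theorem D]{GM}, $\Gamma_H$ is virtually compact special provided that they are as well.

Let $V$ be a cell stabiliser. It has infinite index, so $V\cap N$ has infinite index in $N$. The group $V$ is hyperbolic, hence finitely presented, and it acts on a Cayley tree of $H$ with all point stabilisers equal to $V\cap N$. By Dunwoody's resolution \cite[Proposition 2.2]{GL}, $V$ splits as a finite graph of finitely generated groups, each fixing a point of that tree. These groups are free, and they are quasiconvex by (E2). Wise's hierarchy theorem \cite[Theorem 13.3]{Wise} says that a hyperbolic graph of virtually compact special groups with quasiconvex edge groups is virtually compact special. So $V$ is, as required.

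Finally, (E3) applies to every finite-index subgroup of $H$. By M.~Hall's theorem, every finitely generated subgroup of $H$ is an intersection of these.
\end{proof}

Next we describe codimension one homologically. All (co)homology has coefficients in $\FF$. For $K\leq\Gamma_H$, put $N_K=K\cap N$ and $\Sigma_K=\HH/N_K$. The group $K$ acts by conjugation on $H_1(N_K)=H_1(\Sigma_K)$.

\begin{lem}\label{lem:homology}
Let $H$ be free and convex-cocompact, and let $K\leq\Gamma_H$ be such that $N_K$ has infinite index in $N$.
\begin{enumerate}
\item If $K$ surjects onto $H$ and fixes a non-zero class in $H_1(\Sigma_K)$, then a subgroup of index at most $2$ in $K$ has codimension one.
\item If $K$ has codimension one, then its image in $H$ has finite index, and $K$ fixes a non-zero class in $H_1(\Sigma_K)$ that has zero intersection with every class.
\end{enumerate}
\end{lem}

\begin{proof}
Realise $\Gamma_H$ as the fundamental group of a $\Sigma$--bundle over a finite rose. The cover $M_K$ corresponding to $K$ is a $\Sigma_K$--bundle over a graph, which is finite exactly when the image of $K$ has finite index in $H$. Since $H^0_c(\Sigma_K)=0$, there is an exact sequence
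\[
0\to H^1_c(M_K)\to\bigoplus_{\text{vertices}}H^1_c(\Sigma_K)\to\bigoplus_{\text{edges}}H^1_c(\Sigma_K),
\]
where the last map takes the difference across each edge. So $H^1_c(M_K)$ is zero if the graph is infinite. Otherwise, restriction to a fibre identifies it with the $K$--invariant part of $H^1_c(\Sigma_K)\cong H_1(\Sigma_K)$.

If $M_K$ has more than one end, some non-zero class in $H^1_c(M_K)$ dies in $H^1(M_K)$. Its restriction then dies in $H^1(\Sigma_K)$, which proves (2).

For (1), take a compactly supported cocycle $u$ that is non-zero in $H^1_c(M_K)$. If $u=\delta\chi$ for a $0$--cochain $\chi$, then neither $\chi$ nor $1+\chi$ has compact support, so $M_K$ has more than one end. Otherwise $u$ pulls back to some $\delta\chi$ on a connected double cover, whose deck transformation exchanges $\chi$ and $1+\chi$. As $M_K$ is non-compact, neither has compact support, so the double cover has more than one end.
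\end{proof}

A \emph{wall} for $H$ is a pair $(K,c)$ such that:
\begin{itemize}
\item $K\leq\Gamma_H$ is quasiconvex, has infinite index, and surjects onto $H$;
\item $c\subset\Sigma_K$ is a finite union of disjoint simple closed geodesics, whose homology class is non-zero, is fixed by $K$, and has zero intersection with every class.
\end{itemize}
Every mod $2$ class on a surface is represented by an embedded multicurve, so we obtain:

\begin{cor}\label{cor:wall}
If $H$ is free and convex-cocompact and $\Gamma_H$ is virtually compact special, then a finite-index subgroup of $H$ has a wall. \qed
\end{cor}

When $H$ is trivial, one can take $K$ to be generated by $\alpha$ and $c$ to be the core of the annulus $\Sigma_K$. This is the example to keep in mind below.

\section{Lamination lemmas}\label{sec:lemmas}

\subsection{Shadows}
Let $P\leq N$ be non-trivial, finitely generated and of infinite index. The \emph{gaps} of $P$ are the components of $S^1-\Lambda P$; the group $P$ acts freely, properly and cocompactly on their union. Let $Z_P$ be the convex core of $\HH/P$. If $P$ is cyclic, we regard $Z_P$ as an annulus of width zero, with two boundary circles.

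A \emph{colouring} of $P$ is a non-constant $P$--invariant map from its gaps to $\{+,-\}$. It divides $\partial Z_P$ into two parts $\partial^\pm Z_P$, which represent the same class $[P]\in H_1(P)$.

For $\lambda\in\partial\CC$, the \emph{shadow} $E_\lambda(P)\subset S^1$ is the set of endpoints of the lines in $\lambda^*$ that have points of $\Lambda P$ on both sides.

\begin{lem}\label{lem:shadow}
The shadow $E=E_\lambda(P)$ has the following properties.
\begin{enumerate}
\item\label{item:closed} $E$ is a closed $P$--invariant subset of $S^1-\Lambda P$, and it meets every gap.
\item\label{item:arcs} Each component $I$ of $S^1-(\Lambda P\cup E)$ is cut off by a leaf, which is a limit of leaves with both endpoints in $I$.
\item\label{item:saturated} A simple line with one endpoint in $E$ has both endpoints in $E$.
\item\label{item:nbhd} Every $P$--invariant open neighbourhood $O$ of $E$ contains another, $O'$, such that no simple line joins $O'$ to $S^1-O$.
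\item\label{item:bicolour} If $P$ is coloured, uncountably many leaves join gaps of different colours.
\end{enumerate}
\end{lem}

\begin{proof}
By (L4), no line of $\lambda^*$ has an endpoint in $\Lambda P$. So the lines defining $E$ are the lines of $\lambda^*$ that meet the convex hull of $\Lambda P$. They form a closed $P$--cocompact set.

Let $\ell$ be the boundary line of the hull that faces a given gap. The points of $E$ in this gap are the endpoints there of the leaves crossing $\ell$ and the vertices there of the polygons crossed by $\ell$. These leaves and polygons cover $\ell$ and are linearly ordered along it. Hence the complementary arcs are cut off by sides of those polygons. By (L2), such a side is approximated by leaves from outside its polygon, and only finitely many of these share an endpoint with it. This proves \eqref{item:closed} and \eqref{item:arcs}.

A line as in \eqref{item:saturated} lies in $\lambda^*$ by (L3). By (L2), either it is one of the lines defining $E$, or it belongs to a polygon whose vertices do not all lie in one gap. All vertices of such a polygon are in $E$.

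If \eqref{item:nbhd} failed then, after translating by $P$, we would find simple lines $p_jq_j$ with $p_j\to p\in E$ and $q_j\to q\notin O$. The simple line $pq$ would contradict \eqref{item:saturated}.

For \eqref{item:bicolour}, suppose that the two endpoints of every leaf have the same colour. Then so do all vertices of each polygon, and we can colour each point of $\HH$ like the leaf or polygon containing it. This colouring is locally constant, hence constant. That is impossible, since endpoints of leaves are dense in $S^1$. So some leaf joins gaps of different colours, and then so do the uncountably many leaves near it.
\end{proof}

\subsection{Walls and laminations}
In this subsection, $(K,c)$ is a wall for a free convex-cocompact group $H$, and $\lambda\in\partial\CC-\partial H$. Put $\Lambda_K=\pi_H^{-1}(\Lambda K)\subset S^1$. The group $K$ acts properly on $S^1-\Lambda_K$, because it does on $\partial\Gamma_H-\Lambda K$.

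\begin{lem}\label{lem:avoid}
No line of $\lambda^*$ has an endpoint in $\Lambda_K$.
\end{lem}

\begin{proof}
It suffices to consider a leaf $pq$. Choose $n_j\in N$ whose orbit points follow a half-leaf towards $p$ with bounded steps. The leaves $n_j^{-1}(pq)$ lie in a compact set, and by (E1) and (L3) the map $\pi_H$ does not identify the endpoints of any leaf of $\lambda$. So the $n_j$ stay uniformly close to a geodesic of $\Gamma_H$ from $\pi_H(q)$ to $\pi_H(p)$, and they converge to $\pi_H(p)$.

If $\pi_H(p)\in\Lambda K$, then by quasiconvexity the $n_j$ lie in a bounded neighbourhood of $K$, hence in finitely many cosets $N_Kn$. This contradicts (L4).
\end{proof}

The next lemma rewrites the class of $c$ using subgroups with disjoint shadows.

\begin{lem}\label{lem:junction}
There is a finite non-empty family $\mathcal P$ of coloured subgroups of $N_K$ such that $\sum_{P\in\mathcal P}[P]=[c]$ in $H_1(N_K)$, and the sets $gE_\lambda(P)$, for $P\in\mathcal P$ and $g\in K/P$, are pairwise disjoint.
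\end{lem}

\begin{proof}
For a lift $\ell\subset\HH$ of a component of $c$, let $E(\ell)$ be the shadow of its stabiliser in $N_K$. Call two lifts \emph{linked} if some line of $\lambda^*$ crosses both. Linked lifts have intersecting shadows. Conversely, if two shadows intersect, then by (L2) either one leaf crosses both lifts or both lifts cross one polygon. In the latter case a side or diagonal crosses both, so the lifts are linked.

Each $E(\ell)$ is cocompact under the stabiliser of $\ell$, and it misses $\Lambda_K$ by Lemma~\ref{lem:avoid}. By properness, there are finitely many $N_K$--orbits of linked pairs. So linking generates an equivalence relation with finitely many orbits of classes, and the stabiliser $P\leq N_K$ of each class is finitely generated.

Fix a class. Let $X$ be the union of its lines and of all segments of lines of $\lambda^*$ that join two of them. This set is connected and $P$--invariant, and it meets no lift of $c$ outside the class. A line of $\lambda^*$ that separates $\Lambda P$ meets $X$. So it crosses a line of the class, or it belongs to a polygon crossed by one. Thus $E_\lambda(P)$ is contained in the union of the $E(\ell)$ over the class, and distinct classes have disjoint shadows. If $g\in K-N_K$ then $g\lambda\neq\lambda$, so by (L3) the $g$--translate of any of these shadows misses all of them.

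The class projects to a multicurve $c_P\subset\HH/P$. Every loop in $\HH/P$ can be homotoped into $X/P$, where it meets $c_P$ exactly as often as its image in $\Sigma_K$ meets $c$, which is an even number of times. So the complement of $c_P$ has a two-colouring that changes across $c_P$, and this assigns colours to the gaps of $P$. If all gaps get the same colour, then $[c_P]=0$. Otherwise $P$ is coloured and $[P]=[c_P]$.

Take one class from each $N_K$--orbit. The corresponding classes $[c_P]$ add up to $[c]\neq0$, so we can let $\mathcal P$ consist of the stabilisers that are coloured.
\end{proof}

\subsection{Long mapping classes acting on the circle}
The following lemma is the only place, apart from Lemma~\ref{lem:long}, where we need the $h_e$ to be long.

\begin{lem}\label{lem:dynamics}
Let $\lambda,\mu\in\partial\CC$. Let $I,I'$ be disjoint open arcs around the two endpoints of a leaf of $\lambda$, and let $F,F'$ be disjoint open arcs around the two endpoints of a leaf of $\mu$. If $h\alpha$ is close enough to $\lambda$ and $h^{-1}\alpha$ is close enough to $\mu$, then $h$ has a lift $\gamma\in\Aut(N)$ that maps one component of $S^1-(F\cup F')$ into $I$ and the other into $I'$.
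\end{lem}

\begin{proof}
The given leaf of $\mu$ crosses lifts of $\alpha$ arbitrarily far out in both directions. Choose two of them, $\ell$ and $\ell'$, that cut off subarcs of $F$ and $F'$ respectively.

We claim that there is $m$ with the following property, for $h^{-1}\alpha$ close enough to $\mu$: any $m$ lifts of $\alpha$ crossed consecutively by a lift of $h^{-1}\alpha$ include both $g\ell$ and $g\ell'$, for some $g\in N$. If not, take counterexamples with $m\to\infty$, and translate their middle crossings into a compact set. By (L1), the lifts of $h^{-1}\alpha$ subconverge to a line of $\mu^*$. By (L2), this line crosses both $g\ell$ and $g\ell'$ for some $g$. Crossing is an open condition, so we have a contradiction.

Shrink $I$ and $I'$ so that one lift $a$ of $\alpha$ crosses every line from $I$ to $I'$. Infinitely many leaves of $\lambda$ run from $I$ to $I'$. So by (L1), at least $m$ lifts of $h\alpha$ do too, once $h\alpha$ is close to $\lambda$. The lifts of $h\alpha$ running from $I$ to $I'$ are crossed consecutively by $a$.

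Let $\gamma_0$ be any lift of $h$, and apply the claim to $\gamma_0^{-1}a$. We get $g\in N$ such that $\gamma=\gamma_0g$ sends both $\ell$ and $\ell'$ to lines from $I$ to $I'$. The components of $S^1-(F\cup F')$ lie in the two arcs between $\ell$ and $\ell'$, and $\gamma$ sends one of these arcs into $I$ and the other into $I'$.
\end{proof}

\section{Pieces}\label{sec:pieces}

Let $\mathcal P,\mathcal Q$ be finite non-empty families of coloured subgroups, and let $h\in\MCG$. A \emph{junction} is a coset $x=\gamma R$, where either $R\in\mathcal P$ and $\gamma\in N$, or $R\in\mathcal Q$ and $\gamma\in\Aut(N)$ is a lift of $h$. Cosets of different members of $\mathcal P\sqcup\mathcal Q$ count as different junctions, so $N$ acts on junctions with one orbit for each member. A junction has a limit set $\Lambda(x)=\gamma\Lambda R$ with coloured gaps, a convex \emph{hull}, and a \emph{core}, which is the quotient of the hull by $\Stab_N(x)=\gamma R\gamma^{-1}$. Given $R$--invariant sets $C_R\subset S^1$, we write $C(x)=\gamma C_R$.

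Suppose that the cores of one junction from each orbit embed disjointly in a finite cover $\Sigma'$ of $\Sigma$. Cut them out, and suppose that the remaining compact surface $Y^\circ$ is connected. Now attach to $Y^\circ$ two copies $Z^+,Z^-$ of each core $Z$, gluing $Z^\pm$ along $\partial^\pm Z$ only. We call the resulting surface $Y$ a \emph{piece}.

A piece is locally isometric to $\Sigma$ and has non-empty geodesic boundary. So $\pi_1Y$ embeds in $N$ with infinite index, and the universal cover $\widetilde Y$ is a convex subset of $\HH$. The lifts of the $Z^\pm$ to $\widetilde Y$ are the hulls of distinct junctions, which we call the \emph{junctions of $\widetilde Y$}. By construction:
\begin{equation}\label{eq:nocross}
\parbox{0.85\textwidth}{$\widetilde Y$ does not pass through any lift of a core $Z\subset\Sigma'$ from a side of one colour to a side of the other.}
\end{equation}

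\begin{prop}\label{prop:piece}
Let $\lambda,\mu\in\partial\CC$. Put $E_R=E_\lambda(R)$ for $R\in\mathcal P$, and $E_R=E_\mu(R)$ for $R\in\mathcal Q$. For each $R$, let $O'_R\subset S^1-\Lambda R$ be an $R$--invariant open neighbourhood of $E_R$. Then there are non-empty $R$--invariant open sets $C_R$, with $C_R\cup O'_R=S^1-\Lambda R$, that have the following property.

If $h\alpha$ is close enough to $\lambda$ and $h^{-1}\alpha$ is close enough to $\mu$, then there is a piece $Y$ such that the sets $\Lambda(x)\cup C(x)$, for the junctions $x$ of $\widetilde Y$, are pairwise disjoint.
\end{prop}

\begin{proof}
The idea is to hide each component of $C(x)$ behind another junction.

\emph{Step 1: choosing arcs.} For each $R$, the complement of $O'_R$ in $S^1-\Lambda R$ is $R$--cocompact and misses $E_R$. So it is covered by the interiors of finitely many $R$--orbits of closed arcs, each arc lying in its own component of $S^1-(\Lambda R\cup E_R)$. We take at least one orbit, call these arcs the \emph{cut arcs}, and let $C_R$ be the union of their interiors.

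Choose a representative $J$ of each orbit. By Lemma~\ref{lem:shadow}\eqref{item:arcs}, there are a larger closed arc $\hat J$ in the same component, and open arcs $I_J,I'_J\subset\hat J-J$ on opposite sides of $J$, such that a leaf runs from $I_J$ to $I'_J$. This is a leaf of $\lambda$ if $R\in\mathcal P$, and of $\mu$ if $R\in\mathcal Q$.

Fix $P_0\in\mathcal P$ and $Q_0\in\mathcal Q$. For each representative $J$ belonging to a member of $\mathcal P$, choose a leaf of $\mu$ joining gaps of $Q_0$ of different colours, and closed arcs $F_J,F'_J$ around its endpoints. By Lemma~\ref{lem:shadow}\eqref{item:bicolour} and (L2), we can take all these endpoints in distinct $Q_0$--orbits. They lie in $E_{Q_0}$. So, if the arcs are small, their $Q_0$--translates are pairwise disjoint, and they miss both $\Lambda Q_0$ and the translates of the arcs $\hat J$ belonging to $Q_0$. Make the symmetric choices, using $P_0$ and $\lambda$, for the representatives belonging to members of $\mathcal Q$. Nothing so far depends on $h$.

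\emph{Step 2: a graph of junctions.} Let $J$ be a representative belonging to $P\in\mathcal P$. By Lemma~\ref{lem:dynamics}, applied to $I_J,I'_J$ and the interiors of $F_J,F'_J$, there is a lift $\gamma_J$ of $h$ such that, after possibly exchanging $F_J$ and $F'_J$,
\begin{equation}\label{eq:neck}
\interior\hat J\cup\interior\gamma_JF_J=S^1\qquad\text{and}\qquad J\subset\interior\gamma_JF'_J.
\end{equation}
Join the junctions $P$ and $\gamma_JQ_0$ by an edge. This edge has a \emph{port} at each end, namely $\hat J$ at $P$ and $\gamma_JF_J$ at $\gamma_JQ_0$. It also has a \emph{back arc} $\gamma_JF'_J$ at $\gamma_JQ_0$.

If $J$ belongs to $Q\in\mathcal Q$, do the same with a lift $\gamma_J$ of $h^{-1}$, and translate the result by a lift $\gamma$ of $h$. This joins $\gamma Q$ to $\gamma\gamma_JP_0$.

Taking all $N$--translates, we obtain a graph on the set of junctions, whose quotient by $N$ is finite and connected. By Step 1, the ports and back arcs at a junction $x$ are pairwise disjoint, miss $\Lambda(x)$, and form finitely many $\Stab_N(x)$--orbits.

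\emph{Step 3: ping-pong.} By \eqref{eq:neck}, the complement of the port at one end of an edge lies in the interior of the port at the other end. Consider a non-backtracking path from $x$ to $x'$. By induction on its length, $\Lambda(x')$ and all back arcs at $x'$ lie in the interior of the port at $x$ of its first edge.

So each component $T$ of the graph is a tree, and the junctions in $T$ have pairwise disjoint hulls. Moreover, the back arcs of the edges of $T$ are pairwise disjoint and miss all $\Lambda(x)$ with $x\in T$. Every cut arc lies in the back arc of its own edge, so
\begin{equation}\label{eq:tree}
\text{the sets $\Lambda(x)\cup C(x)$, for $x\in T$, are pairwise disjoint.}
\end{equation}
The group $G=\Stab_N(T)$ acts cocompactly on $T$ with finitely generated stabilisers, so it is finitely generated. Its limit set is the closure of $\bigcup_{x\in T}\Lambda(x)$, and therefore misses every cut arc of every $x\in T$. The convex core $Z_G$ contains disjoint embedded copies of the cores, one for each $N$--orbit of junctions.

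\emph{Step 4: the cover.} There is a finite cover $\Sigma'=\HH/N'$, with $G\leq N'$, in which $Z_G$ embeds with connected complement. To see this, add to $G$ finitely many elements of $N$ that pair small disjoint half-planes in the funnels of $\HH/G$. By Klein's combination theorem, the cover corresponding to the larger group contains $Z_G$, and we can arrange that all boundary circles of $Z_G$ are joined there by arcs outside $Z_G$. Apply Scott's theorem to the union of $Z_G$ and these arcs.

We check that $Y^\circ$ is connected. A gap of $\Lambda(x)$, for $x\in T$, is not covered by the ports at $x$, and all other hulls of $T$ lie in the disjoint half-planes spanned by those ports. So each side of the hull of $x$ can be joined to a gap of $G$ while avoiding the other hulls of $T$. Hence each boundary circle of $Y^\circ$ is joined in $Y^\circ$ to the connected set $\Sigma'-Z_G$. We thus have a piece $Y$.

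\emph{Step 5: disjointness.} Let $x\neq x'$ be junctions of $\widetilde Y$. They lie in $N'$--translates of $T$, and if they lie in the same translate then \eqref{eq:tree} applies. So suppose that $x\in T$ and $x'\in gT$, with $g\in N'-G$.

The hulls of $\Lambda G$ and $g\Lambda G$ are a positive distance apart. So $g\Lambda G$ lies in a gap $D$ of $G$, and $\Lambda G$ lies in a gap $D'$ of $gGg^{-1}$, and $D\cup D'=S^1$. It suffices to show that $\Lambda(x)\cup C(x)$ misses $D$, since by symmetry $\Lambda(x')\cup C(x')$ then misses $D'$.

Certainly $\Lambda(x)$ misses $D$. Suppose that a cut arc of $x$ meets $D$, and let $y\in T$ be the other end of its edge. As $D$ misses $\Lambda(y)$, it lies in the gap of $\Lambda(y)$ containing the back arc of this edge. Hence so does $\Lambda(x')$. But $\Lambda(x)$ lies in the port of this edge at $y$, which has the other colour. The convex set $\widetilde Y$ contains the hulls of $x$ and $x'$, so it passes through the hull of $y$ from one colour to the other. This contradicts \eqref{eq:nocross}.
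\end{proof}

\section{Combining walls}\label{sec:combination}

\begin{proof}[Proof of Theorem~\ref{thm:combination}]
We may assume that $\mathcal G$ has an edge. By Lemma~\ref{lem:long} and Theorem~\ref{thm:criterion}, it suffices to find a quasiconvex subgroup of codimension one in $\Gamma=\Gamma_H$.

We first reduce to the case where each $H_v$ has a wall. By Corollary~\ref{cor:wall}, a subgroup $H'_v$ of finite index $d_v$ has one. Let $d=\prod_vd_v$, and replace $v$ by $d/d_v$ vertices with group $H'_v$. Give each of them a half-edge $(g,e)$ for every edge $e$ starting at $v$ and every $g$ in a set of representatives for $H'_v\backslash H_v$. There are $d$ half-edges over each $e$. Match them with those over $\bar e$, and label the edge formed by $(g,e)$ and $(g',\bar e)$ with $gh_eg'^{-1}$.

A component of this graph of groups defines a finite-index subgroup of $H$, up to conjugacy. It satisfies the hypotheses of the theorem, with the points $g\lambda_e$. So we assume from now on that each $H_v$ has a wall $(K_v,c_v)$.

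\emph{Choices.} For each edge $e$ starting at $v$, let $\mathcal P_e$ be the family given by Lemma~\ref{lem:junction} for $\lambda_e$. As $e$ ranges over the edges starting at $v$, the shadows $gE_{\lambda_e}(P)$, for $P\in\mathcal P_e$ and $g\in K_v/P$, are pairwise disjoint; for different edges this follows from (L3). They miss $\Lambda_{K_v}$ by Lemma~\ref{lem:avoid}. Since $K_v$ acts properly on $S^1-\Lambda_{K_v}$, we can choose $P$--invariant open neighbourhoods $O_P$ of the shadows such that
\begin{equation}\label{eq:O}
\text{the sets $gO_P$ are pairwise disjoint and miss $\Lambda_{K_v}$.}
\end{equation}
Choose $O'_P\subset O_P$ as in Lemma~\ref{lem:shadow}\eqref{item:nbhd}. These choices do not depend on the $h_e$.

For one orientation $e$ of each edge, apply Proposition~\ref{prop:piece} to $\mathcal P_e$, $\mathcal P_{\bar e}$ and $h_e$. Once every $h_e\alpha$ is close enough to $\lambda_e$, we obtain sets $C_P$ and pieces $Y_e$.

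\emph{The group $K$.} Let $M_v$ be a $\Sigma$--bundle over a rose with fundamental group $\Gamma_{H_v}$. Join the base fibres of the $M_v$ by one copy of $\Sigma\times[0,1]$ for each edge, glued using $h_e$. This gives a $\Sigma$--bundle $M$ over a graph, with $\pi_1M=\Gamma$.

We build a graph of spaces $W$ mapping to $M$. For each $v$, take two copies $W_v^\pm$ of the cover of $M_v$ corresponding to $K_v$. For each edge $e$, take $Y_e$, mapped to the middle fibre of that edge. Each core $Z^\pm\subset Y_e$ comes from a subgroup $P\leq K_v\cap N$, where $v$ is an end of $e$. Join it by a mapping cylinder to the image of $Z_P$ in the fibre $\Sigma_{K_v}$ of $W_v^\pm$.

Since the $Y_e$ are connected, $W$ is connected and $K=\pi_1W$ surjects onto $H$. The homomorphism $K\to\Gamma$ is injective on vertex groups. The Bass--Serre tree $\mathcal S$ of $W$ is bipartite, with \emph{wall vertices} and \emph{piece vertices}.

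The boundaries of all fibres of $\widetilde M$ are canonically identified with $S^1$. Each edge $x$ of $\mathcal S$ is a lift of a core, so it determines subsets $\Lambda(x),O(x),O'(x),C(x)$ of $S^1$, equivariantly under $K$. Define the compact sets
\[
A(x)=S^1-O(x),\qquad B(x)=S^1-C(x).
\]
Both contain $\Lambda(x)$, and we have $A(x)\subset\Lambda(x)\cup C(x)$ and $B(x)\subset\Lambda(x)\cup O'(x)$. Writing $\pi=\pi_H$, we deduce the following.
\begin{enumerate}[(a)]
\item $\pi(A(x))$ and $\pi(B(x)-\Lambda(x))$ are disjoint. Indeed, by (E1), the map $\pi$ only identifies endpoints of simple lines.
\item If $x\neq x'$ share a wall vertex, then $B(x')\subset A(x)$. This follows from \eqref{eq:O}, as $\Lambda P\subset\Lambda_{K_v}$.
\item If $x\neq x'$ share a piece vertex, then $A(x')\subset B(x)$ and $A(x')\cap A(x)=\emptyset$. This follows from Proposition~\ref{prop:piece}.
\end{enumerate}
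By (b), (c) and induction along paths in $\mathcal S$,
\begin{equation}\label{eq:nest}
\Lambda(x')\subset\begin{cases}A(x)&\text{if $x'$ lies on the wall side of $x$,}\\ B(x)&\text{if $x'$ lies on the piece side of $x$.}\end{cases}
\end{equation}

\begin{claim}\label{claim:injective}
The map $K\to\Gamma$ is injective, and $K\cap N$ has infinite index in $N$.
\end{claim}

\begin{proof}
If two edges $x,x'$ have different wall vertices, the path between them passes through a piece vertex. So $\Lambda(x)\cap\Lambda(x')=\emptyset$, by (c) and \eqref{eq:nest}. An element of the kernel preserves each $\Lambda(x)$, hence fixes a wall vertex, hence is trivial.

The closure of $\bigcup_{x'}\Lambda(x')$ is $K$--invariant and lies in $A(x)\cup B(x)$, for any fixed $x$. A gap of $\Lambda(x)$ that meets $C(x)$ also meets $O(x)$, and it is covered by these two open sets. So they intersect, that is, $A(x)\cup B(x)\neq S^1$. Finite-index subgroups of $N$ act minimally on $S^1$, so $K$ contains none.
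\end{proof}

\begin{claim}\label{claim:qc}
$K$ is quasiconvex in $\Gamma$.
\end{claim}

\begin{proof}
The edge groups and the groups $\pi_1Y_e$ are quasiconvex in $\Gamma$ by (E2). So is each $K_v$. Indeed, by (E1) and Lemma~\ref{lem:avoid}, the maps $\pi$ and $\pi_{H_v}$ identify the same pairs of points of $\Lambda_{K_v}$. Hence the limit set of $K_v$ in $\partial\Gamma$ is equivariantly homeomorphic to $\partial K_v$, and all its points are conical.

Choose orbit representatives $w_0$ for the vertices and edges of $\mathcal S$, and for $w=gw_0$ put $X_w=g\Stab_K(w_0)$. These subsets of $K$ are uniformly quasiconvex in $\Gamma$. The limit set of $X_x$ is $\pi(\Lambda(x))$, and $X_x$ lies in a uniform neighbourhood of $X_u$ whenever $u$ is an endpoint of $x$.

Next, any geodesic from $\pi(p)$ to $\pi(q)$, with $p\in A(x)$ and $q\in B(x)$, passes uniformly close to $X_x$. We may assume that $x$ is an orbit representative. If $q\in\Lambda(x)$, the statement follows from quasiconvexity of $X_x$. Otherwise, translating by $\Stab_K(x)$, we may assume that $q$ lies in a fixed compact subset of $B(x)-\Lambda(x)$. By (a), the image of this subset is disjoint from the compact set $\pi(A(x))$. So the geodesic passes uniformly close to the identity.

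Now let $x_0,\dots,x_r$ be the edges of a geodesic in $\mathcal S$. Let $\eta$ be a geodesic of $\Gamma$ from a point of $\pi(\Lambda(x_0))$ to a point of $\pi(\Lambda(x_r))$. By \eqref{eq:nest} and the previous paragraph, $\eta$ has a point $y_i$ uniformly close to each $X_{x_i}$, and we can take $y_0$ and $y_r$ arbitrarily far out along its two ends. The segment of $\eta$ between $y_i$ and $y_{i+1}$ stays uniformly close to $X_u$, where $u$ is the common vertex of $x_i$ and $x_{i+1}$. These segments cover the segment from $y_0$ to $y_r$, so $\eta$ lies in a uniform neighbourhood of $K$.

The union of the sets $\pi(\Lambda(x))$ is dense in $\Lambda K$. So the same conclusion holds for all geodesics joining points of $\Lambda K$, and $K$ is quasiconvex.
\end{proof}

\begin{claim}\label{claim:class}
$K$ fixes a non-zero class in $H_1(K\cap N)$.
\end{claim}

\begin{proof}
The group $K\cap N$ is the fundamental group of the cover $\widehat W\to W$ with deck group $H$. This cover lies over the Bass--Serre tree of the free product $H$. Over a vertex $u$ of type $v$ are two spaces $\Sigma_u^\pm$, each homotopy equivalent to $\Sigma_{K_v}$. Over each edge is a copy of some $Y_e$. Since $K_v$ fixes $[c_v]$, this class determines classes $c_u^\pm\in H_1(\Sigma_u^\pm)$. Put $\omega_u=c_u^++c_u^-\in H_1(\widehat W)$.

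Consider an edge from $u$ to $u'$. The boundary of the corresponding surface $Y_e^\circ$ consists of the curves $\partial^\pm Z\subset Z^\pm$. By Lemma~\ref{lem:junction}, these curves fall into four sets, representing $c_u^+$, $c_u^-$, $c_{u'}^+$ and $c_{u'}^-$. So $\omega_u=\omega_{u'}$. Hence all $\omega_u$ equal one class $\omega$, which is invariant under the deck group.

For every $u$, choose a class in $H^1(\Sigma_u^+)$ taking the value $1$ on $c_u^+$, and take the zero class on $\Sigma_u^-$. Pull these classes back to the cores $Z^\pm$. Their total value on each $\partial Y_e^\circ$ is $1+0+1+0=0$. As $Y_e^\circ$ is connected, they extend over it. By Mayer--Vietoris, we get a class in $H^1(\widehat W)$ taking the value $1$ on $\omega$. So $\omega\neq0$.
\end{proof}

By Claims~\ref{claim:injective} and~\ref{claim:class} and Lemma~\ref{lem:homology}, a subgroup of index at most $2$ in $K$ has codimension one in $\Gamma$. It is quasiconvex by Claim~\ref{claim:qc}.
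\end{proof}

\section{Schottky, random and cobounded subgroups}\label{sec:examples}

We now prove Corollary~\ref{cor:examples}. By Theorem~\ref{thm:criterion}, it suffices in each case to apply Theorem~\ref{thm:combination}. The vertex groups will be trivial or generated by a pseudo-Anosov. Their extensions are surface groups or closed hyperbolic $3$--manifold groups, so they are virtually compact special \cite{Agol}.

\begin{proof}[Proof of Corollary~\ref{cor:examples}\eqref{item:powers}]
Take $\mathcal G$ to be a rose with $n$ petals and trivial vertex group. As $k\to\infty$, the $2n$ sequences $\phi_i^{\pm k}\alpha$ converge to distinct points $\lambda_i^\pm\in\partial\CC$.

For $\langle\phi_1,\phi_2^k\rangle$, take one petal and vertex group $\langle\phi_1\rangle$. We must check that $\phi_1^j\lambda_2^+\neq\lambda_2^-$ for all $j$. Two pseudo-Anosovs sharing one fixed point share both. So equality would force $\phi_1^j$ to exchange $\lambda_2^+$ and $\lambda_2^-$. Then $j\neq0$ and $\phi_1^{2j}$ fixes $\lambda_2^+$, contrary to independence.
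\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}\eqref{item:random}]
Let $\overline{\mathcal C}=\CC\cup\partial\CC$, with a compatible metric. By Theorem~\ref{thm:combination}, there is an open set $\mathcal U\subset\overline{\mathcal C}^{\,2n}$, containing all tuples of distinct boundary points, such that $\langle h_1,\dots,h_n\rangle$ has the required properties whenever $(h_i\alpha,h_i^{-1}\alpha)_i\in\mathcal U$.

Let $(w_k)$ be one of the walks. By \cite[Theorem 1.1]{MT}, $w_k\alpha$ almost surely converges to a boundary point, whose law $\nu$ has no atoms. The same holds for the reflected walk, with a law $\check\nu$.

Write $w_k=u_kv_k$, where $u_k$ is the product of the first $\lfloor k/2\rfloor$ steps. The distance in $\overline{\mathcal C}$ from $w_k\alpha$ to $u_k\alpha$ tends to $0$ in probability. So does the distance from $w_k^{-1}\alpha$ to $v_k^{-1}\alpha$, because $(v_k^{-1},w_k^{-1})$ is distributed like two positions of the reflected walk. Since $u_k$ and $v_k$ are independent, $(w_k\alpha,w_k^{-1}\alpha)$ converges in law to $\nu\times\check\nu$.

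So the $2n$--tuple defined by the $n$ walks converges in law to $(\nu\times\check\nu)^n$. This measure gives full mass to the open set $\mathcal U$, so the tuple lies in $\mathcal U$ with probability tending to $1$.
\end{proof}

For the last two cases we use carrier graphs of nearly minimal length, as in \cite{Souto}. We also use the fact that the systole map sends Teichm\"uller segments in a given thick part to uniform quasigeodesics in $\CC$ \cite{MM,Ham10}. In particular, if $X$ is as in the definition of $\kappa$--coboundedness, the systole map quasi-isometrically embeds the $\kappa$--neighbourhood of $X$, with constants depending only on $\Sigma$ and $\kappa$.

\begin{proof}[Proof of Corollary~\ref{cor:examples}\eqref{item:systole} and \eqref{item:two}]
Suppose that $(H_k)$ is a sequence of counterexamples, with invariant sets $X_k$. In case \eqref{item:systole}, we assume that their minimal translation lengths tend to infinity. In case \eqref{item:two}, we put $n=2$ and assume that they are pairwise non-conjugate. We pass to subsequences freely.

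A \emph{carrier} for $H_k$ consists of a finite connected graph of rank at most $n$, an epimorphism from its fundamental group to $H_k$, and an equivariant map from the vertices of its universal cover to $X_k$. Each edge then has a Teichm\"uller length. Choose carriers whose total length is within $1$ of the infimum. Removing vertices of valence $1$ or $2$ does not increase length, so we may assume that the graph is independent of $k$. We may also assume that each edge either has bounded length or is \emph{long}, meaning that its length tends to infinity.

Collapse a maximal forest of bounded edges. The total length stays within a constant of the infimum, and the remaining bounded edges are loops. Let $\mathcal G$ be the graph formed by the vertices and the long edges.

Use mapping classes to move the point assigned to each vertex into a fixed compact set. Each edge is now labelled by a mapping class. The bounded loops at $v$ have finitely many possible labels, so we may assume that they generate a group $H_v$ independent of $k$. Up to conjugacy, $H_k$ is the group defined by $\mathcal G$, the $H_v$, and the labels $h_e$ of the long edges. The segments representing a long oriented edge $e$ subconverge to a thick ray, and their images in $\CC$ are uniform quasigeodesics. So $h_e\alpha$ converges to a point $\lambda_e\in\partial\CC$.

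In case \eqref{item:systole}, all $H_v$ are trivial. In case \eqref{item:two}, there is a long edge, because the $H_k$ are pairwise non-conjugate. If some vertex had two bounded loops, then $\mathcal G$ would be a tree, and we could delete a long terminal edge, contradicting near-minimality. So each $H_v$ is trivial or infinite cyclic. In the latter case it has unbounded orbits in $X_k$, hence in $\CC$, so its generator is pseudo-Anosov.

It remains to check the conditions on the $\lambda_e$. Below, $t$ is a large number, $k$ is large in terms of $t$, and $O(1)$ denotes a bound independent of both.

Suppose that $\lambda_e\in\partial H_v$, where $e$ starts at $v$. Then the point at distance $t$ along $e$ is within $O(1)$ of an $H_v$--translate of the initial point of $e$. This holds in $\CC$ by hyperbolicity, and hence in Teichm\"uller space. Sliding the initial end of $e$ along the corresponding loop at $v$ shortens the carrier by $t-O(1)$, a contradiction.

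Suppose that $\lambda_e=g\lambda_{e'}$, where $e\neq e'$ start at $v$ and $g\in H_v$. After sliding $e'$ along $g$, which changes lengths by $O(1)$, we may assume that $g=1$. As before, the points at distance $t$ along $e$ and $e'$ are within $O(1)$ of each other, and so of a common point of $X_k$. Fold the two initial segments onto one new edge ending at that point. This again shortens the carrier by $t-O(1)$, a contradiction.

So Theorem~\ref{thm:combination} applies to $H_k$ for all large $k$, and these groups are not counterexamples.
\end{proof}

\end{document}
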